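\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sy}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\vt}{\vartheta}
\newcommand{\bo}{\bar\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

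\begin{document}

\title{Power laws for the moduli of a randomly wrinkled plate\\ of the F\"oppl-von K\'arm\'an type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the effective moduli of a plate whose mid-surface is a Gaussian field with spectrum $|k|^{-2-2H}$ on the wavelengths between $1$ and $L$. Ko\v{s}mrlj and Nelson predicted that the bending rigidity grows like $L^H$ and that the stretching moduli decay like $L^{-H}$. We prove this for all sufficiently small $H>0$ and every amplitude of the wrinkles, and we identify the prefactor and the Poisson ratio to leading order in $H$. For every $H\in(0,2)$ we prove that the plate stiffens in bending and softens in stretching at a power rate.
\end{abstract}

\section{Introduction}

Plate models can be derived from three dimensional nonlinear elasticity by $\Gamma$-convergence, see \cite{FJM}. If the plate has a microstructure, its effective moduli are given by a cell formula. Such formulas are known for periodic materials \cite{NV}, for stationary random materials \cite{HPV} and for periodically wrinkled shells \cite{HMP}. These works do not describe how the moduli behave when the microstructure spreads over more and more scales.

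Vel\v{c}i\'c \cite{V} treated a plate with periodic wrinkles whose amplitude is comparable with the thickness. He found that, once the in-plane displacement is suitably corrected, the shape function $\theta$ enters the energy only through a term $\theta\nabla^2v$ in the stretching strain, where $v$ is the deflection. Bending and stretching are thus coupled by the height of the wrinkles, and no derivative of $\theta$ appears. This is the idea on which we build. It makes the cell formula suitable for rough surfaces.

Rough mid-surfaces were studied by Ko\v{s}mrlj and Nelson \cite{KN,KN2} under the name of warped membranes. They took a frozen Gaussian profile with spectrum $|k|^{-d_h}$. For $d_h=2+2H>2$ they predicted that on the scale $L$ the bending rigidity and the Young modulus satisfy
\begin{equation}\label{KN}
\kappa_L\sim L^{H},\qquad Y_L\sim L^{-H},
\end{equation}
and that the Poisson ratio becomes universal. The prediction rests on numerical simulations and on the self-consistent screening approximation of Le Doussal and Radzihovsky \cite{LR}, in which the Poisson ratio is $-1/3$. We know of no rigorous result on this power law beyond the elementary bounds $1\lesssim\kappa_L\lesssim L^{2H}$.

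Here we define $\kappa_L$ and $Y_L$ by the cell formula of \cite{V}, for the profile with the wavelengths above $L$ removed. We prove (\ref{KN}), with matching upper and lower bounds, for $0<H\le H_0$ and every amplitude. The Poisson ratio at large $L$ tends to $-1/3$ as $H\to0$. In the whole range $0<H<2$, which contains the case $d_h=4$ emphasized in \cite{KN}, we prove
$$L^{\beta}\lesssim\kappa_L\lesssim L^{2H-\beta}\quad\text{for some }\beta>0,$$
and that $\kappa_LY_L$ does not depend on $L$. We do not determine the exponent for $H>H_0$. The precise statement is Theorem \ref{main}.

The closest mathematical work concerns diffusion in a random incompressible flow. Logarithmic growth of the effective diffusivity was obtained in \cite{CMOW,ABK1}, among others. Armstrong, Bou-Rabee and Kuusi \cite{ABK2} proved a power law for small Hurst exponent. Our proof of (\ref{KN}) follows their general scheme: coarse-grained matrices, their sensitivity to a smooth perturbation, an induction over scales and an approximate recurrence. We also use the multiscale Poincar\'e inequality of \cite{AKM} and the div-curl and pigeonhole argument of \cite{AK}. Those results concern scalar equations of the second order and do not apply to plates, so we prove all the estimates that we need. What makes this possible is that the cell problem of \cite{V} is one complex equation of the fourth order, in which $\theta$ multiplies the null Lagrangian $\det\nabla^2v$. The complex form of shell equations goes back to Novozhilov \cite{Nov}, and our spectral representation is the analogue of the one in \cite{AM}. The bounds for arbitrary $H$ come from a separate argument, which needs no small parameter.

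We write $\Sy=\R^{2\times2}_{\sym}$ and $F\cdot G=\tr(F^TG)$. This product is extended bilinearly to complex matrices, and $|F|^2=F\cdot\bar F$. By $J$ we denote the cofactor map on $\Sy$. It equals $1$ on multiples of the identity and $-1$ on trace-free matrices, and $\dv J\nabla^2v=0$ for every $v$. Squares have sides parallel to the axes. A square $U$ has \emph{level} $j$ if its side is $2^j$. Its center is $x_U$, the concentric square of half the side is $U/2$, and $\cD_k(U)$ is its partition into $4^k$ equal squares. The norms $\|\cdot\|_{C^\alpha(U)}$, $0<\alpha\le2$, are computed after rescaling $U$ to the unit square. For a random variable, $\|\cdot\|_q$ is the $L^q$ norm. We write $A\lesssim B$ for $A\le CB$, and $A=O(B)$ for $|A|\lesssim B$. Unless we say otherwise, $C$ depends only on the function $\chi$ fixed below.

\section{Setting up the problem}

We take an isotropic material with Young modulus $Y$ and Poisson ratio $\nu\in(-1,1)$, and we measure heights in units of the thickness. The quadratic form of plate theory is
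$$Q_2(G)=12\kappa\,G\cdot(1+\nu J)G=Y\,G\cdot(1-\nu J)^{-1}G,\qquad \kappa=\frac{Y}{12(1-\nu^2)}.$$
Let the shape function $\theta$ be a centered stationary ergodic field. As usual, we identify random variables with stationary fields. In the space $L^2$ of $\Sy$-valued random variables, let $\cP$ and $\mathcal E$ be the closures of the Hessians and of the symmetrized gradients of smooth stationary fields. The orthogonal projection $\Pi$ onto $\cP$ is the Fourier multiplier $G\mapsto(G\cdot n\otimes n)\,n\otimes n$, where $n=k/|k|$, and it vanishes on constants. Looking at each frequency separately we get
\begin{equation}\label{helm}
L^2=\Sy\oplus\mathcal E\oplus J\cP\quad\text{(orthogonal sum)},\qquad \cP\perp J\cP .
\end{equation}
The effective energy of the stretching strain $G$ and the curvature $F$ is
\begin{equation}\label{cell}
\cQ(G,F)=\inf_{e\in\mathcal E,\ w\in\cP}\E\Big[Q_2\big(G+e+\theta(F+w)\big)+\frac1{12}Q_2(F+w)\Big].
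\end{equation}
For periodic $\theta$, with $\E$ the mean over the cell, $\frac12\cQ(\sym\nabla u+\frac12\nabla v\otimes\nabla v,-\nabla^2v)$ is the density of the $\Gamma$-limit in \cite{V}. For random $\theta$ we take (\ref{cell}) as the definition. The usual shallow shell strain $\sym(\nabla u+\nabla\theta\otimes\nabla v)$ takes the form $\sym\nabla u-\theta\nabla^2v$ used here when $u$ is replaced by $u-\theta\nabla v$. We put
$$\vt=(Y/\kappa)^{1/2}\theta,\qquad a=1+i\vt J .$$

We now describe the random wrinkles. Fix a smooth, radial, positive definite function $\chi$ supported in the unit disc, with $\chi(0)=1$. Let $\gamma>0$ and $0<H<2$. Our probability space is generated by independent centered Gaussian fields $\vt_j$, $j\ge1$, with
$$\E[\vt_j(x)\vt_j(y)]=\gamma^2\int_{2^{j-1}}^{2^j}r^{2H}\chi\Big(\frac{x-y}r\Big)\frac{dr}r .$$
We set $\vt_j=0$ for $j\le0$, $\vt_{\le n}=\sum_{j\le n}\vt_j$ and $\vt_{(n,m]}=\vt_{\le m}-\vt_{\le n}$. For $L=2^N$ we denote by $\cQ_L$ the form (\ref{cell}) for $\vt=\vt_{\le N}$. The spectral density of this field is
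$$\gamma^2|k|^{-2-2H}\int_{|k|}^{L|k|}t^{1+2H}\hat\chi(t)\,dt .$$
Thus it is the profile of \cite{KN}, with smooth cutoffs at the wavelengths $1$ and $L$. For $j\in\mathbb Z$ we write
$$\gamma_j=\gamma2^{jH},\qquad \sigma_j^2=\E\vt_{\le j}^2,\qquad \bo_j=\Big(1+\frac34\sigma_j^2\Big)^{1/2}.$$
For $j\ge0$ we have $\sigma_j^2=(\gamma_j^2-\gamma^2)/(2H)$.

Note that $\E|\nabla^k\vt_l|^2\le C_k\gamma_l^24^{-kl}$ for all $k$. The Sobolev embedding, the equivalence of Gaussian moments and a union bound give, for $U$ of level $n$ and $q\ge1$,
\begin{equation}\label{g1}
\Big\|\sup_U\big(|\vt_l|+2^l|\nabla\vt_l|+4^l|\nabla^2\vt_l|\big)\Big\|_q\lesssim \sqrt q\,\gamma_l\,(1+(n-l)_+)^{1/2}.
\end{equation}
If $H\le1/2$, then $\zeta=\vt_{(n,m]}$ therefore satisfies
\begin{equation}\label{g2}
\|\zeta(x_U)\|_q\lesssim\sqrt{q(m-n)}\,\gamma_m,\qquad \big\|\,\|\zeta-\zeta(x_U)\|_{C^2(U)}\big\|_q\lesssim\sqrt q\,\gamma_n .
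\end{equation}

Let $\vt$ be one of the fields $\vt_{\le n}$, or a smooth periodic function with mean zero. Consider the symmetric operator $\cT w=\Pi(\vt Jw)$ on $\cP$. In the periodic case it is bounded. In the Gaussian case we first define it on the elements of finite chaos order. The projection $\Pi$ preserves each Wiener chaos. Multiplication by $\vt$ maps the chaoses of order at most $m$ to those of order at most $m+1$, with norm at most $2\sigma_n\sqrt{m+1}$. So all these elements are analytic vectors, and by Nelson's theorem \cite[Theorem X.39]{RS} the closure of $\cT$ is self-adjoint. We denote it again by $\cT$.

For $F\in\Sy$ we define $b_F=\Pi(\vt JF)$ and the corrector
$$\Psi_F=F-i(1+i\cT)^{-1}b_F .$$
Then $\E[y\cdot a\Psi_F]=0$ for every $y\in\cP$ (of finite chaos order, in the Gaussian case). Take for $y$ the Hessians of mollified polynomial random variables, and recall that polynomials are dense in $L^3$. It follows that almost every realization of $\Psi_F$ is a Hessian with $\dv\dv(a\Psi_F)=0$. With $R=(1+\cT^2)^{-1}$ we define real symmetric operators $s\ge1$ and $\tau$ on $\Sy$ by
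\begin{equation}\label{defs}
F'\cdot sF=F'\cdot F+\E[b_{F'}\cdot Rb_F],\qquad F'\cdot\tau F=-\E[b_{F'}\cdot\cT Rb_F].
\end{equation}
Since $(1+i\cT)^{-1}=R-i\cT R$, we have
\begin{equation}\label{corr}
\E\Psi_F=F,\qquad \E[a\Psi_F]=(s+i\tau)F,\qquad \E[\Psi_F\cdot\overline{\Psi_{F'}}]=F\cdot sF' .
\end{equation}

\begin{theorem}\label{formula}
With $W=\sqrt Y JG+\sqrt\kappa\,\tau F$ we have
$$\cQ(G,F)=\kappa\,F\cdot(s+\nu J)F+W\cdot(s-\nu J)^{-1}W .$$
For $\vt=\vt_{\le n}$ we have $\tau=0$, and $s$ has the form $s_n=\omega_n+\mu_nJ$ with real $\omega_n,\mu_n$. Hence $\cQ_L$ is the energy of an isotropic plate with bending rigidity, Young modulus and in-plane Poisson ratio
\begin{equation}\label{moduli}
\kappa_L=\kappa\,\omega_N,\qquad Y_L=\frac{Y}{\omega_N},\qquad \nu_L=\frac{\nu-\mu_N}{\omega_N}.
\end{equation}
\end{theorem}

\begin{proof}
The energy in (\ref{cell}) is finite only if $\vt w\in L^2$. Such $w$ form a core for $\cT$. We minimize in $e$ by duality and use (\ref{helm}). This leaves
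$$Q_2(G+\E[\theta w])+\kappa\,\E|b_F+\cT w|^2+\kappa\,\E|w|^2+\kappa F\cdot(1+\nu J)F .$$
The first term is the maximum over $F'\in\Sy$ of
$$-2\sqrt{\kappa Y}\,F'\cdot JG-2\kappa\,\E[b_{F'}\cdot w]-\kappa F'\cdot(1-\nu J)F' .$$
The resulting quadratic functional is uniformly convex in $w$ and uniformly concave in $F'$, so we may minimize in $w$ first. By (\ref{defs}),
$$\min_w\E\big[|w|^2+|b_F+\cT w|^2-2b_{F'}\cdot w\big]=F\cdot(s-1)F-F'\cdot(s-1)F'-2F'\cdot\tau F .$$
Maximization in $F'$ gives the formula. The substitution $\vt\to-\vt$ preserves the Gaussian law and changes the sign of $\tau$, so $\tau=0$. By isotropy the symmetric operator $s$ commutes with rotations, which gives its form.
\end{proof}

It remains to find the size of $s_n$. In the third section we prove deterministic estimates for the equation $\dv\dv(a\nabla^2\psi)=0$ on a square. In the fourth section we apply them on all scales and prove the main result.

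\section{Coarse graining}

In this section $\vt$ is a fixed continuous function on a closed square $\bar U$, and $a=1+i\vt J$. The constants do not depend on $\vt$ or $U$. We denote by $\av f_U$ the mean of $f$ over $U$, and we put $(f,g)_U=\av{f\cdot\bar g}_U$ and $\|f\|_U^2=(f,f)_U$. Let $E_kf$ be the function equal to $\av f_{U'}$ on each $U'\in\cD_k(U)$. We use the weak norm
$$[f]_U=\sum_{k\ge0}2^{-k/2}\|E_kf\|_U$$
and the complex Hilbert space
$$\cH(U)=\{X=\nabla^2\psi:\ \psi\in H^2(U;\mathbb C),\ \dv\dv(aX)=0\}.$$
This space does not change when a constant is added to $\vt$. We omit the index $U$ when the square is clear.

\begin{lemma}\label{weak}
For $0<\alpha\le1$ we have
\begin{equation}\label{w1}
|\av{\varphi\,(f-\av f)}|\lesssim\|\varphi\|_{C^\alpha}\sum_{k\ge1}2^{-\alpha k}\av{|E_kf-\av f|},\qquad |\av{\varphi f}|\lesssim\|\varphi\|_{C^1}[f].
\end{equation}
If $g\in\Sy+\nabla^2H^2_0(U)$ and $X$ is a Hessian, then
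\begin{equation}\label{w2}
|\av{\zeta Jg\cdot X}|\lesssim\|\zeta\|_{C^2}[g][X].
\end{equation}
If $X\in\cH(U)$, then
\begin{equation}\label{w3}
\|X\|^2_{U/2}\lesssim[X]_U[aX]_U .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $U$ is the unit square. The estimates (\ref{w1}) follow from the identity
\begin{equation}\label{mart}
\av{\varphi f}=\av\varphi\av f+\sum_{k\ge1}\av{(E_k\varphi-E_{k-1}\varphi)E_kf}.
\end{equation}
Let $u\in H^1(U)$ have mean zero, and let $z$ be the solution with mean zero of the Neumann problem $-\Delta z=u$. Cosine series give $\|z\|_{H^2}\lesssim\|u\|$. We apply (\ref{mart}) to $\|u\|^2=\av{\nabla\bar z\cdot\nabla u}$ and get $\|u\|\lesssim\sum_{l\ge0}2^{-l}\|E_l\nabla u\|$. Used on the squares of $\cD_k(U)$, this gives
$$\|u-E_ku\|\lesssim\sum_{l\ge k}2^{-l}\|E_l\nabla u\|\le2^{-k/2}[\nabla u].$$
Hence $\|\varphi u-E_k(\varphi u)\|\lesssim2^{-k/2}\|\varphi\|_{C^1}[\nabla u]$, and (\ref{mart}) yields
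\begin{equation}\label{prod}
|\av{\varphi uf}|\lesssim\|\varphi\|_{C^1}[\nabla u][f].
\end{equation}
Let $g=F+\nabla^2v$ with $v\in H^2_0(U)$. Since $\dv JX=0$,
$$\av{\zeta Jg\cdot X}=\av{\zeta JF\cdot X}-\av{(\nabla v\otimes\nabla\zeta)\cdot JX}.$$
As $|F|\le[g]$, (\ref{w2}) follows from (\ref{w1}) and (\ref{prod}).

Finally let $X=\nabla^2\psi\in\cH(U)$, where $\psi$ and $\nabla\psi$ have mean zero. Take a cutoff function $\varphi\ge0$ equal to $1$ on $U/2$, and test the equation with $\varphi\bar\psi$. We get
$$\av{\varphi|X|^2}=-\re\av{aX\cdot(2\nabla\varphi\otimes\nabla\bar\psi+\bar\psi\nabla^2\varphi)}.$$
Now (\ref{w3}) follows from (\ref{prod}) and $[\nabla\psi]\lesssim\|\nabla\psi\|\lesssim[X]$.
\end{proof}

The analogue of (\ref{cell}) with Dirichlet conditions is the quadratic form
$$A_U(F,G)=\min\big\{\|g\|^2+\|f-\vt Jg\|^2:\ g\in F+\nabla^2H^2_0(U),\ f\in G+J\sym\nabla H^1_0(U;\R^2)\big\}$$
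on $\Sy\times\Sy$. By Korn's inequality there is a unique minimizer $(g,f)$. We put
$$\Phi_U(F,G)=g+i(f-\vt Jg),$$
so that $A_U=\|\Phi_U\|^2$.

\begin{lemma}
We have $\Phi(F,G)\in\cH(U)$ and
\begin{equation}\label{riesz}
(X,\Phi(F,G))=\av{aX}\cdot F-i\av X\cdot G,\qquad X\in\cH(U).
\end{equation}
If $\tilde A,\tilde\Phi$ correspond to $\vt+\zeta$, then for every $(F,G)$
\begin{equation}\label{pert}
\tilde A-A=-\av{\zeta\,(J\re\Phi\cdot\im\tilde\Phi+J\re\tilde\Phi\cdot\im\Phi)}.
\end{equation}
\end{lemma}

\begin{proof}
Put $g'=f-\vt Jg$. The Euler-Lagrange equations are $\dv Jg'=0$ and $\dv\dv(g-\vt Jg')=0$. The first one says that $g'$ is a Hessian. Since $a\Phi=g-\vt Jg'+if$ and $\dv\dv f=0$, we have $\Phi\in\cH(U)$.

Let $X\in\cH(U)$. For every competitor $(g_1,f_1)$ in the definition of $A_U(F,G)$, integration by parts gives
\begin{equation}\label{null}
\av{\re(aX)\cdot g_1+\im X\cdot f_1}=\re\av{aX}\cdot F+\im\av X\cdot G .
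\end{equation}
For the minimizer the left side is $\re(X,\Phi)$. This is the real part of (\ref{riesz}), and we get the imaginary part by replacing $X$ with $iX$.

The competitors do not depend on $\vt$. So we can use (\ref{null}) with $X=\Phi$ and the competitor $(\tilde g,\tilde f)$, and then exchange the roles of the two fields. This gives
$$A=\re(\Phi,\tilde\Phi)+\av{\zeta J\tilde g\cdot g'},\qquad \tilde A=\re(\Phi,\tilde\Phi)-\av{\zeta Jg\cdot\tilde g'},$$
and (\ref{pert}) follows.
\end{proof}

The next quantities measure how well $a$ is approximated on $U$ by a constant operator.

\begin{definition}
An operator $s=\omega+\mu J$ is \emph{admissible} if $\omega>0$ and $|\mu|\le\omega/2$. For such $s$ choose $F_1,F_2,F_3\in\Sy$ orthonormal for the product $F\cdot sF'$. We define $B(F,G)=F\cdot sF+G\cdot s^{-1}G$ and
\begin{gather*}
Z_F=\Phi_U(F,0)+i\Phi_U(0,sF),\qquad D(U)=\sum_{p=1}^3\|Z_{F_p}\|^2,\qquad M(U)=\sum_{p=1}^3\|\Phi_U(0,sF_p)\|^2,\\
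D^*(U)=\sup_{k\ge0}\,2^{-k/4}\max_{U'\in\cD_k(U)}D(U'),\qquad \lambda(U)=1+D^*(U).
\end{gather*}
When necessary we write $D(U;\vt,s)$, and similarly for the other quantities.
\end{definition}

By (\ref{riesz}),
\begin{equation}\label{Z}
(X,Z_F)=\av{(a-s)X}\cdot F,\qquad X\in\cH(U).
\end{equation}
Thus $D$ and $M$ are the squared Hilbert-Schmidt norms of the maps $X\mapsto s^{-1/2}\av{(a-s)X}$ and $X\mapsto s^{1/2}\av X$ on $\cH(U)$. In particular $D^*$ is finite, $M\lesssim\omega$, and $M$ does not change when a constant is added to $\vt$.

\begin{lemma}\label{basic}
Let $s$ be admissible.
\begin{enumerate}[i)]
\item $D=\tr(B^{-1}A)-6$ and $M\le6+D$.
\item For $X\in\cH(U)$ we have $\omega|\av X|^2\lesssim M\|X\|^2$, and
$$\omega[X]^2+\omega^{-1}[aX]^2\lesssim\lambda\|X\|^2,\qquad [(a-s)X]^2\lesssim\omega D^*\|X\|^2 .$$
\item Let $Z'_F$ be equal, on each $U'\in\cD_k(U)$, to the field $Z_F$ of the square $U'$. Then
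$$4^{-k}\sum_{U'\in\cD_k(U)}D(U')-D(U)=\sum_p\|Z'_{F_p}-Z_{F_p}\|^2\ge0 .$$
\item If $s'=\omega'+\mu'J$ is admissible and $t\in\R$, then
$$D(U;\vt+t,s')\lesssim\frac\omega{\omega'}\Big(D+\frac{|s-s'|^2+t^2}{\omega^2}(1+D)\Big),\qquad D=D(U;\vt,s).$$
\item $[\Phi(F,0)-F]^2\lesssim\lambda D^*|F|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{riesz}) we have $\im(\Phi(F_p,0),\Phi(0,sF_p))=-1$. Hence $\|Z_{F_p}\|^2=A(F_p,0)+A(0,sF_p)-2$, which gives i). The description of $D$ and $M$ as Hilbert-Schmidt norms gives the first claim of ii). Applied on $\cD_k(U)$, it also gives
\begin{equation}\label{Ek}
\omega\|E_kX\|^2\lesssim2^{k/4}\lambda\|X\|^2,\qquad\|E_k((a-s)X)\|^2\lesssim2^{k/4}\omega D^*\|X\|^2 ,
\end{equation}
and the rest of ii) follows. The same description gives iv), because $a+itJ-s'=(a-s)+(s-s'+itJ)$. By (\ref{Z}), $Z_F$ is the orthogonal projection of $Z'_F$ onto $\cH(U)$, which is iii).

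To prove v), let $|F|=1$ and $P=\Phi_U(F,0)$. Let $P'$ be equal to $\Phi_{U'}(F,0)$ on each $U'\in\cD_k(U)$. The minimizers on the small squares together form a competitor on $U$. So the form $4^{-k}\sum A_{U'}-A_U$ is nonnegative, and its value at $(F,0)$ is $\|P'-P\|^2$. By i) its trace relative to $B$ is at most $2^{k/4}D^*$. Thus $\|P'-P\|^2\lesssim2^{k/4}\omega D^*$, and ii), used on each $U'$, gives $\|E_k(P'-P)\|^2\lesssim2^{k/2}\lambda D^*$. The function $E_kP'-F=i\im E_kZ'_F$ satisfies the same bound, since $\|Z'_F\|_{U'}^2\lesssim\omega D(U')$. We sum over $k$.
\end{proof}

In the following lemma a perturbation of $\vt$ is compared with the effective rigidity $\omega$, and not with the ellipticity constant of $a$, which is $1$. This is what allows us to treat wrinkles of growing amplitude. We write $\pi(\eta)=\eta^2+\eta^4$.

\begin{lemma}\label{sens}
Let $s$ be admissible, $\zeta\in C^2(\bar U)$, $\eta=\|\zeta\|_{C^2(U)}/\omega$ and $\lambda=\lambda(U;\vt,s)$. Then
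$$D(U;\vt+\zeta,s)\lesssim D(U;\vt,s)+\lambda^3\pi(\eta).$$
\end{lemma}

\begin{proof}
Suppose first that $\eta\lambda\le c_0$, where $c_0\le1$ is a small constant. The index $t\in[0,1]$ will refer to $\vt+t\zeta$. By (\ref{pert}),
\begin{equation}\label{deriv}
\frac d{dt}A_t=-2\av{\zeta J\re\Phi_t\cdot\im\Phi_t}.
\end{equation}
Put $M^*_t=\sup_k2^{-k/4}\max_{U'\in\cD_k(U)}M_t(U')$. This is a bounded function of $t$, and $M_0^*\le6\lambda$. For $U'\in\cD_k(U)$ and $X\in\cH_t(U')$ we have
$$\omega[X]_{U'}^2\lesssim2^{k/4}M_t^*\|X\|_{U'}^2,\qquad\|\zeta-\zeta(x_{U'})\|_{C^2(U')}\lesssim2^{-k}\eta\omega .$$
In computing $M_t(U')$ we may replace $\zeta$ by $\zeta-\zeta(x_{U'})$. So (\ref{deriv}) and (\ref{w2}) give $|\frac d{dt}M_t(U')|\lesssim\eta M_t^*M_t(U')$. It follows that $M_t^*\le6\lambda+C\eta\int_0^t(M^*_{t'})^2dt'$. If $c_0$ is small, this implies $M_t^*\le12\lambda$ on $[0,1]$.

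Now write $P=\Phi_t(F_p,0)$, $V=\Phi_t(0,sF_p)$ and $Z=P+iV$. Then
$$J\re P\cdot\im P+J\re V\cdot\im V=J\re P\cdot\im Z-J\re V\cdot\re Z .$$
From Lemma \ref{basic} i), (\ref{deriv}) and (\ref{w2}) we obtain
$$\Big|\frac d{dt}D_t\Big|\lesssim\eta\lambda\,(6+D_t)^{1/2}D_t^{1/2}\lesssim D_t+\eta^2\lambda^2 .$$
Hence $D_1\lesssim D_0+\eta^2\lambda^2$.

Suppose next that $\eta\lambda>c_0$. For $U'\in\cD_k(U)$ we have $\lambda(U')\le2^{k/4}\lambda$. So the first case applies on $U'$ to $\zeta-\zeta(x_{U'})$ as soon as $C2^{-3k/4}\eta\lambda\le c_0$. The smallest such $k$ satisfies $2^{k/4}\lesssim\eta\lambda$, and for this $k$
$$1+D(U';\vt+\zeta-\zeta(x_{U'}),s)\lesssim1+D(U';\vt,s)\lesssim\eta\lambda^2 .$$
By Lemma \ref{basic} iv) and iii), $D(U;\vt+\zeta,s)\lesssim(1+\eta^2)\eta\lambda^2\lesssim\lambda^3\pi(\eta)$.
\end{proof}

\section{Scaling of the moduli}

\subsection{Lower and upper bound for arbitrary roughness}

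In this subsection $H\in(0,2)$ and $\gamma>0$ are arbitrary, and the constants may depend on them. Let $|F|=1$, let $\Psi=\Psi_F$ be the corrector for $\vt_{\le N}$, and put $S=F\cdot s_NF=\E|\Psi|^2$. With $\alpha=H/2$ and $r=2^{-\alpha}$ we define
$$\Gamma(U)=(1-r)\sum_{k\ge0}r^k\av{|E_k\Psi|^{3/2}}_U .$$
By Jensen's inequality, $|\av\Psi_U|^{3/2}\le\Gamma(U)\le\|\Psi\|_U^{3/2}$. The next lemma rests on the fact that a nearly constant curvature cannot solve the equation on a typical large square.

\begin{lemma}\label{growth}
There exists $\beta\in(0,H]$ such that $\E\Gamma(U)\lesssim(2^{-\beta j}S)^{3/4}$ for every square $U$ of level $j$, $1\le j\le N$.
\end{lemma}

\begin{proof}
\emph{Step 1: good squares.} Fix nonzero $\varphi_1,\varphi_2,\varphi_3\in C_c^\infty((0,1)^2)$ with disjoint supports. Let $U'$ be a square of level $n\in[1,N]$, and let $h_p$ be the field $\nabla^2\varphi_p$ transported to $U'$ by translation and dilation. For $1\le l\le N$ define the linear map
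$$\cG_{l,U'}:\Sy\to\R^3,\qquad G\mapsto\big(\av{\vt_l\,h_p\cdot JG}_{U'}\big)_{p=1,2,3}.$$
For $l\le n$ put $\vt_{l,U'}=\vt_l$. For $l>n$ let $\vt_{l,U'}$ be $\vt_l$ minus its affine Taylor polynomial at $x_{U'}$. Let $\Lambda$ be a constant, to be chosen in Step 3. We call $U'$ \emph{good} if $\sum_l\|\vt_{l,U'}\|_{C^\alpha(U')}\le\Lambda\gamma_n$ and the smallest singular value of $\sum_l\cG_{l,U'}$ is at least $\gamma_n/\Lambda$.

For an affine function $\ell$ and a test function $\varphi$, the field $\ell\nabla^2\varphi=\sym\nabla(\ell\nabla\varphi-\varphi\nabla\ell)$ is orthogonal to $JX$ for every Hessian $X$. Therefore the equation $\av{h_p\cdot a\Psi}_{U'}=0$ can be written as
$$\Big(\sum_l\cG_{l,U'}\av\Psi\Big)_p=i\av{h_p\cdot\Psi}-\sum_l\av{\vt_{l,U'}\,h_p\cdot J(\Psi-\av\Psi)},$$
where all means are over $U'$. On a good square, (\ref{w1}) and Jensen's inequality give
\begin{equation}\label{good}
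|\av\Psi|^{3/2}\lesssim\sum_kr^k\av{|E_k\Psi-\av\Psi|^{3/2}}+\gamma_n^{-3/2}\av{|\Psi|^{3/2}}.
\end{equation}

\emph{Step 2: iteration.} The function $\phi(x)=|x|^{3/2}$ is homogeneous and strictly convex. So for every $\eps>0$ there is $C_\eps$ such that
$$\phi(y)\le\eps\phi(x)+C_\eps\big(\phi(x+y)-\phi(x)-D\phi(x)y\big).$$
We use this in (\ref{good}) with $x=\av\Psi$, $y=E_k\Psi-\av\Psi$ and a small $\eps$. The linear term has mean zero, and we get
$$\Gamma(U')\lesssim\big(\Gamma(U')-|\av\Psi|^{3/2}\big)+\gamma_n^{-3/2}\av{|\Psi|^{3/2}}.$$
Let $\Gamma^+(U')$ be the mean of $\Gamma$ over $\cD_1(U')$. The definition of $\Gamma$ gives
$$r\big(\Gamma^+(U')-\Gamma(U')\big)=(1-r)\big(\Gamma(U')-|\av\Psi|^{3/2}\big).$$
Thus $\Gamma\le\Gamma^+$ on every square, and there is $\rho<1$ such that $\Gamma\le\rho\,\Gamma^++\gamma_n^{-3/2}\av{|\Psi|^{3/2}}$ on good squares.

For $x\in U$ let $U_n(x)$ be the dyadic subsquare of level $n$ that contains $x$. Put $j'=\lfloor j/2\rfloor$, and let $N(x)$ be the number of $n\in(j',j]$ for which $U_n(x)$ is good. By iteration,
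$$\Gamma(U)\le\av{\rho^{N(x)}\|\Psi\|^{3/2}_{U_{j'}(x)}}_U+C\gamma_{j'}^{-3/2}\av{|\Psi|^{3/2}}_U .$$
H\"older's inequality gives
$$\E\Gamma(U)\lesssim\Big(\sup_x\big(\E\rho^{4N(x)}\big)^{1/4}+2^{-3Hj/4}\Big)S^{3/4}.$$
It is enough to show that the probability of $N(x)<j/4$ is exponentially small in $j$, uniformly in $x$.

\emph{Step 3: counting.} Fix $x$, write $U_n=U_n(x)$ and put $c=\min\{H,2-H\}/8$. By (\ref{g1}), the $L^q$ norm of $\|\vt_{l,U_n}\|_{C^\alpha(U_n)}/\gamma_n$ is at most $C\sqrt{q(1+n-l)}\,2^{-H(n-l)/2}$ for $l\le n$. For $l>n$ it is at most $C\sqrt q\,2^{-(2-H)(l-n)}$. Hence the variables
$$\xi_{l,n}=2^{2c|l-n|}\|\vt_{l,U_n}\|_{C^\alpha(U_n)}/\gamma_n$$
are uniformly sub-Gaussian. Put $\xi_n=\sum_l2^{-c|l-n|}\xi_{l,n}$. In $\sum_{n=1}^j\xi_n$ we group the terms according to $l$, with all $l>j$ in one group. We obtain a sum of $j+1$ independent, uniformly sub-Gaussian variables. With probability at least $1-e^{-j}$ this sum is at most $C_1j$. In that case $\xi_n\le8C_1$ for all but $j/8$ values of $n$.

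The law of $\cG_{n,U_n}/\gamma_n$ does not depend on $n$, and it is a nondegenerate Gaussian law. Indeed, a nontrivial linear combination of the entries is the integral of $\vt_n$ against a nonzero function with compact support, whose Fourier transform is nonzero almost everywhere. So, for every $T\ge0$, the matrix $\gamma_n^{-1}\sum_{|l-n|\le T}\cG_{l,U_n}$ has the law of a fixed multiple of a standard Gaussian matrix plus an independent matrix. Let $I_n$ be the event that its smallest singular value is less than $\eps$. On $I_n$ one row is within $\sqrt3\,\eps$ of the span of the other two. We can therefore fix $\eps$, independently of $T$, so that $I_n$ has probability at most $1/16$.

The events $I_n$ with $n$ in one residue class modulo $2T+1$ are independent. By Hoeffding's inequality, at most $j/8$ of the events $I_1,\dots,I_j$ occur, except with exponentially small probability. If $\xi_n\le8C_1$, then
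$$\sum_{|l-n|>T}|\cG_{l,U_n}|\le C2^{-cT}C_1\gamma_n\le\eps\gamma_n/2$$
for a suitable fixed $T$. If in addition $I_n$ does not occur, then $U_n$ is good with $\Lambda=\max\{8C_1,2/\eps\}$. Thus $N(x)\ge j/2-j/4$, except with exponentially small probability.
\end{proof}

\begin{corollary}\label{allH}
For $L=2^N$ we have $L^\beta\lesssim s_N\lesssim L^{2H-\beta}$.
\end{corollary}

\begin{proof}
For $U$ of level $N$ we have $1=|\E\av\Psi_U|^{3/2}\le\E\Gamma(U)$, which gives the lower bound. For $U$ of level $j$, (\ref{w1}) gives $|\av{\vt_jJF\cdot\Psi}_U|\lesssim\|\vt_j\|_{C^\alpha(U)}\Gamma(U)^{2/3}$. By (\ref{corr}), stationarity and H\"older's inequality,
$$S=1+i\sum_{j=1}^N\E[\vt_jJF\cdot\Psi]\lesssim1+\sum_{j=1}^N\gamma_j2^{-\beta j/2}S^{1/2}\lesssim L^{H-\beta/2}S^{1/2}.$$
This is the upper bound.
\end{proof}

\subsection{Homogenization on a fixed number of scales}

From now on $\delta_*=(\gamma^2+3H)^{1/2}$ is small, and the constants again depend only on $\chi$. We put $\delta_j=\gamma_j/\bo_j$. From the formula for $\sigma_j$ we get
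\begin{equation}\label{delta}
\delta_j^2\le3H+\gamma^2/\bo_j^2\le\delta_*^2,\qquad \bo_j\le\bo_{j+1}\le(1+C\delta_*^2)\bo_j .
\end{equation}
For a constant $K\ge3$, to be chosen later, we shall prove the following statement by induction on $j$.

\begin{definition}
We say that $(S_j)$ holds if
\begin{enumerate}[a)]
\item $s_j$ is admissible, $\bo_j/2\le\omega_j\le2\bo_j$ and $|s_j-s_{j-1}|\le\gamma_j$;
\item for every square $U$ of level $j$ and every deterministic $\zeta\in C^2(\bar U)$,
$$\|D(U;\vt_{\le j}+\zeta,s_j)\|_{16}\le K\big(\delta_j^2+\pi(\|\zeta\|_{C^2(U)}/\bo_j)\big).$$
\end{enumerate}
\end{definition}

For $j\le0$ we have $s_j=1$ and $D(U;\zeta,1)\le3\sup|\zeta|^2$, so $(S_j)$ holds. By conditioning, b) can also be used for random $\zeta$ independent of $\vt_{\le j}$. We always assume that $K\delta_*^2\le1$. In the next three lemmas the constants do not depend on $K$.

\begin{lemma}\label{mean}
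Let $\vt=\vt_{\le n}$, let $s=s_n$ be admissible, and put $d=\E D(U)$ for a square $U$. Then
$$B\le\E A_U\le(1+d)B,\qquad \omega_n|\E\av{Z_{F_p}}_U|^2\lesssim d^2 .$$
\end{lemma}

\begin{proof}
Let $\Psi=\Psi_F+i\Psi_{s^{-1}G}$. By (\ref{corr}) and (\ref{riesz}), both $\E\|\Psi\|^2$ and $\E\re(\Psi,\Phi(F,G))$ are equal to $B(F,G)$. The Cauchy-Schwarz inequality gives $B\le\E A$. Since $\tr B^{-1}(\E A-B)=d$, the upper bound follows.

We have $\re\av{\Phi(F,G)}=F$. By (\ref{riesz}), $\im\av{\Phi(F,G)}\cdot G'$ is the bilinear form of $A$ at $(F,G)$ and $(0,G')$. Hence
$$\E\av{\Phi(F,G)}=F+is^{-1}G+O\big(d\,\omega_n^{-1/2}B(F,G)^{1/2}\big).$$
In $Z_{F_p}$ the main terms cancel.
\end{proof}

\begin{lemma}\label{max}
Suppose that $(S_j)$ holds for $j\le n$. Let $U$ have level $n$, let $\zeta$ be deterministic and $\eta=\|\zeta\|_{C^2(U)}/\bo_n$. Then
$$\|D^*(U;\vt_{\le n}+\zeta,s_n)\|_{16}\lesssim K(\delta_n^2+\pi(\eta)).$$
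For $\zeta=0$ the same holds on all squares of level at least $n$.
\end{lemma}

\begin{proof}
Let $U'\in\cD_k(U)$, $j=n-k$ and $\rho=\bo_n/\bo_j\le e^{C\delta_*^2k}$. We apply $(S_j)$ with the perturbation $\zeta+\vt_{(j,n]}$ and use (\ref{g2}). Then we pass from $s_j$ to $s_n$ by Lemma \ref{basic} iv), where $|s_n-s_j|\le k\gamma_n$. For small $\delta_*$ the result is
$$\|D(U';\vt_{\le n}+\zeta,s_n)\|_{16}\lesssim K\rho^6(1+k)^4(\delta_n^2+\pi(\eta))\lesssim K2^{k/16}(\delta_n^2+\pi(\eta)).$$
The maximum over $4^k$ squares costs a factor $2^{k/8}$, and $\sum_k2^{-k/4+k/8+k/16}<\infty$. This proves the first claim. If $\zeta=0$, Lemma \ref{basic} iii) gives $\|D\|_{16}\le K\delta_n^2$ on all levels above $n$, and the same summation applies.
\end{proof}

\begin{lemma}\label{decay}
Suppose that $(S_j)$ holds for $j\le n$, and put $\eps=K\delta_n^2$. If $k\ge2$ and $U$ has level $n+k^2$, then
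$$\E D(U;\vt_{\le n},s_n)\lesssim\eps\,(k^{-1}+2^k\eps)^{1/2}.$$
\end{lemma}

\begin{proof}
Write $\omega=\omega_n$, and let $d_l$ be the expectation of $D(\,\cdot\,;\vt_{\le n},s_n)$ on a square of level $n+l$. This sequence is nonincreasing and $d_0\le\eps$. So there is $l\in\{0,k,\dots,k^2-k\}$ with $d_l-d_{l+k}\le\eps/k$. It is enough to estimate $d_l$.

We therefore let $U$ have level $n+l+k$. Let $Z=Z_{F_p}$, and let $Z'$ be the field built on $\cD_k(U)$ as in Lemma \ref{basic} iii). Then $\E\|Z-Z'\|^2\le\eps/k$. The square $U/2$ is a union of squares of $\cD_k(U)$. By stationarity and (\ref{w3}),
\begin{equation}\label{hole}
\E\|Z'\|_U^2=\E\|Z'\|_{U/2}^2\lesssim\eps/k+(\E[Z]^2)^{1/2}(\E[aZ]^2)^{1/2}.
\end{equation}
By Lemma \ref{max} we have $\|D^*(U)\|_{16}\lesssim\eps$. So Lemma \ref{basic} ii) and (\ref{Ek}) give
\begin{equation}\label{crude}
\E[aZ]^2\lesssim\omega\eps,\qquad\omega\,\E\|E_jZ\|^2\lesssim2^{j/4}\eps .
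\end{equation}

For $j<k/2$ we need a better bound, and we write $\|E_jZ\|\le\|E_k(Z-Z')\|+\|E_jZ'\|$. Put $\hat D=\max_{\cD_k(U)}D\le2^{k/4}D^*(U)$. The field $Z-Z'$ belongs to $\cH(U')$ for each $U'\in\cD_k(U)$, and $\|Z-Z'\|^2\le\hat D$. Hence
$$\omega\,\E\|E_k(Z-Z')\|^2\lesssim\E\big[(1+\hat D)\|Z-Z'\|^2\big]\lesssim\eps/k+2^k\eps^2 .$$
The variables $\omega^{1/2}\av{Z'}_{U'}$, $U'\in\cD_k(U)$, have second moment $O(\eps)$, and by Lemma \ref{mean} their mean is $O(\eps)$. They are independent for squares that do not touch, since $\vt_{\le n}$ has range of dependence $2^n$. Thus
$$\omega\,\E\|E_jZ'\|^2\lesssim4^{j-k}\eps+\eps^2\le2^{-k}\eps+\eps^2 .$$
We use these estimates for $j<k/2$ and (\ref{crude}) for $j\ge k/2$. They give $\omega\,\E[Z]^2\lesssim\eps/k+2^k\eps^2$. We insert this in (\ref{hole}) and sum over $p$.
\end{proof}

\subsection{The recurrence}

In this subsection the constants may depend on $K$.

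\begin{lemma}\label{rec}
Let $n\ge0$ and suppose that $(S_j)$ holds for $j\le n$. Let $T\ge1$ be an integer with $T\delta_n\le1$ and $TH\le1$. Then
$$\Big|s_{n+T}-s_n-\frac{\sigma_{n+T}^2-\sigma_n^2}{8\omega_n}(3+J)\Big|\lesssim\sqrt T\,\delta_n^2\,\omega_n .$$
\end{lemma}

\begin{proof}
We write $s,\omega,\delta$ for $s_n,\omega_n,\delta_n$, so that $\gamma_n$ and $\gamma_{n+T}$ are comparable with $\omega\delta$. Fix $F$ with $|F|=1$ and a square $U$ of level $n$. Put
$$\zeta=\vt_{(n,n+T]},\qquad\xi=\zeta(x_U),\qquad\zeta^\circ=\zeta-\xi .$$
By (\ref{g2}), in every fixed $L^q$ we have $\xi=O(\sqrt T\omega\delta)$ and $\|\zeta^\circ\|_{C^2(U)}=O(\omega\delta)$. Let $A$ and $P$ be $A_U(F,0)$ and $\Phi_U(F,0)$ for the field $\vt_{\le n}$. Let $A^\circ,P^\circ,a^\circ$ and $Z^\circ=Z_F$ correspond to $\vt_{\le n}+\zeta^\circ$. We use the operator $s$ for both fields. By Lemma \ref{max}, both fields satisfy $\|D^*(U)\|_{16}\lesssim\delta^2$. By Lemma \ref{basic} v), the variables $[P-F]$, $[P^\circ-F]$ and $\omega^{-1/2}\|Z^\circ\|$ are $O(\delta)$ in $L^{16}$.

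\emph{Step 1.} By (\ref{pert}) and (\ref{w2}),
$$|A^\circ-A|\lesssim\|\zeta^\circ\|_{C^2}\big([P][P^\circ-F]+[P^\circ][P-F]\big).$$
Together with Lemma \ref{mean} this gives
\begin{equation}\label{r1}
\E A^\circ=F\cdot sF+O(\omega\delta^2).
\end{equation}

\emph{Step 2.} Let $\Psi$ be the corrector $\Psi_F$ for $\vt_{\le n+T}$. Its coefficient is $a^\circ+i\xi J$, so $\Psi$ belongs to the space $\cH(U)$ of $a^\circ$. Define
$$x=F\cdot(s_{n+T}-s)F,\qquad y=\re\E\big[i\xi JF\cdot\av{\Psi-F}\big],\qquad e^2=\omega^{-1}\E\|\Psi-P^\circ\|^2 .$$
Lemma \ref{basic} ii), applied to $\Psi-P^\circ$, and H\"older's inequality give
\begin{equation}\label{r2}
\|[\Psi-F]\|_{3/2}\lesssim e+\delta,\qquad|y|\lesssim\sqrt T\omega\delta(e+\delta).
\end{equation}
By (\ref{riesz}), (\ref{Z}) and (\ref{corr}),
$$\E\re(\Psi,P^\circ)=F\cdot s_{n+T}F-y,\qquad\E\re(\Psi,Z^\circ)=x-y,\qquad\re(P^\circ,Z^\circ)=A^\circ-F\cdot sF .$$
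The first identity and (\ref{r1}) give $\omega e^2=2y-x+O(\omega\delta^2)$. The other two and (\ref{r1}) give $x-y=O(\omega\delta(e+\delta))$. By (\ref{r2}) we get $e^2\lesssim\sqrt T\delta(e+\delta)$. Therefore
\begin{equation}\label{r3}
e\lesssim\sqrt T\delta,\qquad x=y+O(\sqrt T\omega\delta^2),\qquad\E\|\Psi\|^2\lesssim\omega .
\end{equation}

\emph{Step 3.} Put $b=\Pi(\zeta JF)$. The projection $\Pi$ is a contraction that commutes with derivatives. So $b$ is a sum of independent Gaussian fields with the bounds (\ref{g1}), and $\|b\|_{C^1(U)}=O(\sqrt T\omega\delta)$ in every fixed $L^q$. In the definition of $y$ we replace $\xi$ by $\zeta-\zeta^\circ$. By (\ref{w1}), (\ref{r2}), (\ref{r3}) and stationarity,
\begin{equation}\label{r4}
y=\re\big(i\,\E[b\cdot(\Psi-F)]\big)+O(\sqrt T\omega\delta^2).
\end{equation}
Since $\cP\perp J\cP$ and $\E b=0$, we have $\E[b\cdot s\Psi]=\omega\,\E[b\cdot(\Psi-F)]$. The corrector equation, tested with $b$, thus reads
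$$\omega\,\E[b\cdot(\Psi-F)]=-\E\av{b\cdot(a^\circ-s)\Psi}-i\,\E\av{\xi Jb\cdot(\Psi-F)}+i\,\E\av{\zeta^\circ Jb\cdot F}-i\,\E|b|^2 .$$
By (\ref{w1}) and Lemma \ref{basic} ii), the first term on the right is $O(\sqrt T\omega^2\delta^2)$. The second one is $O(T^{3/2}\omega^2\delta^3)$ and the third one is $O(\sqrt T\omega^2\delta^2)$. Since $T\delta\le1$, (\ref{r3}) and (\ref{r4}) give
$$x=\omega^{-1}\E|b|^2+O(\sqrt T\omega\delta^2).$$
By isotropy, $\E|b|^2$ is $\E\zeta^2$ times the mean of $(JF\cdot u\otimes u)^2$ over unit vectors $u$. This mean is $F\cdot(3+J)F/8$.
\end{proof}

\begin{corollary}\label{ode}
Let $m\ge1$ and suppose that $(S_j)$ holds for $j<m$. Then
\begin{equation}\label{asym}
|\omega_m-\bo_m|+\Big|\mu_m-\frac{\bo_m-1}3\Big|\lesssim\Big(H^{1/4}+(\gamma/\bo_m)^{1/3}\Big)\bo_m .
\end{equation}
If $\delta_*$ is small enough, depending on $K$, then part a) of $(S_m)$ holds.
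\end{corollary}

\begin{proof}
Let $T$ be the integer part of $\min\{(12H)^{-1/2},(\bo_m/\gamma)^{2/3}\}$. Let $n_0$ be the first $n\ge0$ with $\bo_n\ge2\gamma T$. Since $\gamma$ is small, $n_0<m$. By (\ref{delta}) we have $T\delta_n\le1$ for $n\ge n_0$, and also $TH\le1$. Put
$$u_n=\omega_n^2-\bo_n^2,\qquad v_n=\mu_n-(\omega_n-1)/3 .$$
Either $n_0=0$ and $u_0=v_0=0$, or $\bo_{n_0}\le4\gamma T$. In both cases $|u_{n_0}|\lesssim\gamma^2T^2$ and $|v_{n_0}|\lesssim\gamma T$.

We divide $(n_0,m]$ into blocks $(n,n']$ of length $T$, the last of which may be shorter. Lemma \ref{rec} and $T\delta_n\le1$ give
$$|u_{n'}-u_n|\lesssim\sqrt T\gamma_n^2,\qquad|v_{n'}-v_n|\lesssim\sqrt T\gamma_n^2/\bo_n .$$
For a full block we have $T\gamma_n^2\lesssim\bo_{n'}^2-\bo_n^2\lesssim\bo_n(\bo_{n'}-\bo_n)$. For the last block we use $\gamma_n\le\bo_n/T$. Summation gives
$$|u_m|\lesssim T^{-1/2}\bo_m^2+\gamma^2T^2,\qquad|v_m|\lesssim T^{-1/2}\bo_m+\gamma T .$$
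This implies (\ref{asym}), and hence the first two claims of a). Lemma \ref{rec} with $T=1$ gives $|s_m-s_{m-1}|\lesssim\delta_*\gamma_m$, which implies the third.
\end{proof}

\subsection{The exact exponent}

\begin{lemma}\label{induction}
There exist $K$ and $\bar\delta>0$, depending only on $\chi$, such that $(S_m)$ holds for all $m$ whenever $\delta_*\le\bar\delta$.
\end{lemma}

\begin{proof}
We shall choose an integer $k\ge2$, then $K$, then $\bar\delta$. Put $T=k^2$. In this proof the implicit constants do not depend on $k$ or $K$. Let $m\ge1$ and suppose that $(S_j)$ holds for $j<m$. By Corollary \ref{ode} we only have to prove b).

Put $n=m-2T$. We take $\bar\delta$ so small that $T\delta_*\le1$, that $2^kK\delta_*^2\le1/k$, and that $\gamma_j$ and $\bo_j$ vary at most by a factor $2$ for $n\le j\le m$. By a) and Lemma \ref{basic} iv), for any field and any $j,l\in[n,m]$,
\begin{equation}\label{change}
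D(\,\cdot\,;\,\cdot\,,s_j)\lesssim D(\,\cdot\,;\,\cdot\,,s_l)+T^2\delta_m^2 .
\end{equation}
Let $U$ have level $m$, let $\zeta$ be deterministic, and put $\mathcal R=\delta_m^2+\pi(\|\zeta\|_{C^2(U)}/\bo_m)$. For $U'\in\cD_T(U)$, which has level $n+T$, define
$$\Xi_{U'}=D(U';\vt_{\le m}+\zeta,s_n).$$
We apply $(S_{n+T})$ with the perturbation $\zeta+\vt_{(n+T,m]}$. Together with (\ref{g2}) and (\ref{change}) it gives
\begin{equation}\label{i1}
\|\Xi_{U'}\|_{16}\lesssim KT^2\mathcal R .
\end{equation}
Let $\mathcal F$ be the $\sigma$-algebra generated by $\vt_{(n,m]}$. We apply Lemma \ref{sens} on $U'$ to the field $\vt_{\le n}$ and the perturbation $\zeta+\vt_{(n,m]}$, and take the conditional expectation. By Lemma \ref{max} we have $\E\lambda(U';\vt_{\le n},s_n)^3\lesssim1$. So Lemma \ref{decay} and (\ref{g1}) give
\begin{equation}\label{i2}
\big\|\E[\Xi_{U'}\,|\,\mathcal F]\big\|_{16}\lesssim(Kk^{-1/2}+C_T)\mathcal R ,
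\end{equation}
where $C_T$ does not depend on $K$.

We split $\cD_T(U)$ into four families, each consisting of squares that do not touch. Conditionally on $\mathcal F$, the variables $\Xi_{U'}$ of one family are independent. By Lemma \ref{basic} iii) and the Marcinkiewicz-Zygmund inequality,
$$\|D(U;\vt_{\le m}+\zeta,s_n)\|_{16}\le\max_{U'}\big\|\E[\Xi_{U'}\,|\,\mathcal F]\big\|_{16}+C2^{-T}\max_{U'}\|\Xi_{U'}\|_{16}.$$
From (\ref{change}), (\ref{i1}) and (\ref{i2}) we conclude that
$$\|D(U;\vt_{\le m}+\zeta,s_m)\|_{16}\le\Big(CK\big(k^{-1/2}+T^22^{-T}\big)+C_T'\Big)\mathcal R .$$
We choose $k$ with $C(k^{-1/2}+T^22^{-T})\le1/2$, and then $K=\max\{3,2C_T'\}$. This gives b).
\end{proof}

We can now state the main result.

\begin{theorem}\label{main}
Let $\gamma>0$ and $L=2^N$, $N\ge1$. There exist $H_0,\gamma_0,C_0>0$, depending only on $\chi$, such that the following holds.
\begin{enumerate}[1.]
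\item Let $0<H\le H_0$. There exists $C$, independent of $L$, such that for all $G,F\in\Sy$
$$C^{-1}\big(L^{-H}|G|^2+L^H|F|^2\big)\le\cQ_L(G,F)\le C\big(L^{-H}|G|^2+L^H|F|^2\big).$$
In particular $\kappa_L/L^H$ and $Y_LL^H$ are bounded above and below by positive constants.
\item Let $0<H\le H_0$ and $\gamma\le\gamma_0$. With $\bo_N^2=1+\frac{3\gamma^2}{8H}(L^{2H}-1)$ we have
$$\Big|\frac{\kappa_L}{\kappa\,\bo_N}-1\Big|+\Big|\nu_L+\frac13-\frac{\nu+1/3}{\bo_N}\Big|\le C_0\Big(H^{1/4}+(\gamma/\bo_N)^{1/3}\Big).$$
\item For every $\gamma>0$,
$$\lim_{H\to0}\ \limsup_{L\to\infty}\Big(\Big|\frac{\kappa_L}{\kappa\,\sigma_N}-\frac{\sqrt3}2\Big|+\Big|\nu_L+\frac13\Big|\Big)=0 .$$
\item For every $H\in(0,2)$ we have $\kappa_LY_L=\kappa Y$. There exist $\beta\in(0,H]$ and $C$, independent of $L$, such that
$$C^{-1}\big(L^{\beta-2H}|G|^2+L^\beta|F|^2\big)\le\cQ_L(G,F)\le C\big(L^{-\beta}|G|^2+L^{2H-\beta}|F|^2\big).$$
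\end{enumerate}
\end{theorem}

\begin{proof}
Since $s_N\ge1$, we have $(1-|\nu|)s_N\le s_N\pm\nu J\le2s_N$. By Theorem \ref{formula}, bounds on $s_N$ therefore give bounds on $\cQ_L$. Part 4 follows from (\ref{moduli}) and Corollary \ref{allH}.

Choose $H_0,\gamma_0$ with $\gamma_0^2+3H_0\le\bar\delta^2$. Part 2 follows from Lemma \ref{induction}, (\ref{asym}) and (\ref{moduli}). For $\gamma\le\gamma_0$, part 1 follows from $(S_N)$ a).

Now let $\gamma$ be arbitrary. For $z>0$ let $s^z$ be the operator $s_N$ for the amplitude $\gamma/z$. By (\ref{defs}),
\begin{equation}\label{stieltjes}
F\cdot s^zF=|F|^2+\E\big[b_F\cdot(z^2+\cT^2)^{-1}b_F\big].
\end{equation}
Hence $s^z\le s^1\le z^2s^z$ for $z\ge1$. With $z=\max\{1,\gamma/\gamma_0\}$ this proves part 1.

To prove part 3, take any sequence of pairs $(H,N)$ with $H\to0$ and $N\to\infty$. Then $\sigma_N^2\ge\gamma^2\log L\to\infty$. Fix $F\ne0$ and put $f(z)=z\,F\cdot s^zF/\sigma_N$. We have
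$$\frac z{z^2+t^2}=\frac12\Big(\frac1{z+it}+\frac1{z-it}\Big).$$
So by (\ref{stieltjes}) the functions $f$ extend holomorphically to $\re z>0$ and have positive real part there. For real $z\ge\gamma/\gamma_0$, (\ref{asym}) shows that $f(z)$ converges to $\frac{\sqrt3}2F\cdot(1+J/3)F$, which does not depend on $z$. Vitali's theorem, applied to the bounded functions $1/(1+f)$, gives the same limit at $z=1$. Thus $s_N/\sigma_N\to\frac{\sqrt3}2(1+J/3)$, and part 3 follows from (\ref{moduli}).
\end{proof}

\begin{remark}
The law also holds for a typical periodic sample, which is the setting in which \cite{V} derives (\ref{cell}) from three dimensional elasticity. Let $H\le H_0$ and $\gamma\le\gamma_0$. Let $\vt^\#$ be the Gaussian field whose covariance is the $4L$-periodization of the covariance of $\vt_{\le N}$, and let $U$ be its cell. On squares of side $L$ the two fields have the same law. So $D=D(U;\vt^\#,s_N)$ satisfies $\|D\|_{16}\lesssim\delta_N^2$, by $(S_N)$ and Lemma \ref{basic} iii). The mean $\av{\vt^\#}_U$ is Gaussian with variance $O(\gamma_N^2)$.

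Let $s^\#,\tau^\#$ be the operators (\ref{defs}) of the periodic function $\vt^\#-\av{\vt^\#}_U$. Its correctors belong to $\cH(U)$, so (\ref{corr}) and (\ref{Z}) give
$$|s^\#+i\tau^\#-s_N|\lesssim(\omega_ND\,|s^\#|)^{1/2}+|\av{\vt^\#}_U| .$$
Since $|s^\#|\le|s_N|+|s^\#-s_N|$, it follows that
$$\|s^\#+i\tau^\#-s_N\|_{16}\lesssim\big(H^{1/2}+\gamma/\bo_N\big)\,\omega_N .$$
By Theorem \ref{formula}, the energy of the sample is thus close to $\cQ_L$ with high probability, uniformly in $L$.
\end{remark}

\begin{remark}
Two parts of the prediction of \cite{KN} are not proved here. We do not know whether one can take $\beta=H$ in part 4 for all $H$, in particular for $d_h=4$. Also, for fixed $H$ we do not show that $\nu_L$ converges. For $H\le H_0$ and $\gamma\le\gamma_0$ we show that its limit points lie within $C_0H^{1/4}$ of $-1/3$, whatever the value of $\nu$.
\end{remark}

\end{document}
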